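\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cok}{\mathrm{cok}J}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{\Large\bf Exotic spheres with bounded degree of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $j\ge 6$, half of the homotopy spheres of dimension $2^j$ admit no effective smooth action of a torus of rank $7$, so that their degree of symmetry is at most $78$. We also show that connected sum with such a sphere destroys almost all toral symmetry of many highly connected manifolds.
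\end{abstract}

\section{Introduction}\label{se:intro}
Throughout, manifolds are smooth, closed, connected and oriented, and group actions are smooth. The question studied here is \emph{how much symmetry can be destroyed by an exotic differentiable structure}. Jiang and Su \cite{JS24} decide, for $n\equiv 5,7 \pmod 8$, which $(n-1)$-connected $(2n+1)$-manifolds with torsion free homology carry a free circle action after a suitable homotopy sphere has been added. Results of this kind leave aside the influence of the homotopy sphere on the group actions, and that influence is our subject.

The \emph{degree of symmetry} $N(M)$ of a manifold $M$ is the largest dimension of a compact Lie group acting effectively on $M$. We write $r(M)$ for the largest rank of a torus acting effectively on $M$. The standard sphere has $N(S^n)=n(n+1)/2$. For exotic $n$-spheres, smaller quadratic bounds were found by W.-Y.~Hsiang \cite{H67} and by W.-C.~Hsiang and W.-Y.~Hsiang \cite{HH69}. Linear bounds were found by Lawson and Yau \cite{LY74} for spheres that bound no spin manifold, and by Straume \cite{Str94} for spheres that bound no parallelizable manifold. Schultz developed homotopy theoretic methods that give finer restrictions for particular spheres; see his survey \cite{S85}. Constructions of actions can be found in \cite{B67,BoQ23,BQ26,BB26}. It is a classical open problem whether some exotic sphere has $N=0$. To our knowledge, all previous upper bounds for infinite families of exotic spheres grow with the dimension.

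In this paper we give a bound that does not depend on the dimension. The spheres come from Mahowald's family $\eta_j$. Let $\Theta_n$ be the group of homotopy $n$-spheres.

\begin{theorem}(\cite{A60}, \cite{M77}, \cite{KM63})\label{th:lambda}
For $j\ge4$ there is a surjective homomorphism $\lambda\colon\Theta_{2^j}\to\Z/2$ such that $\lambda(\Sigma)=1$ if and only if the framed bordism class of $\Sigma$, for any framing, is detected by $h_1h_j$ in the mod $2$ Adams spectral sequence.
\end{theorem}

Let us recall why this holds. In the stem $2^j$ the Adams $E_2$-term vanishes in filtrations $0$ and $1$, and is spanned by $h_1h_j$ in filtration $2$. Mahowald proved that $h_1h_j$ is a permanent cycle. The image of $J$ in this stem consists of $\eta$-multiples of elements of the stem $2^j-1$. These elements have filtration at least $2$, so the image of $J$ has filtration at least $3$. Finally, in dimensions divisible by $4$ every framed manifold is framed bordant to a homotopy sphere.

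Our main result applies to all spheres outside the index two subgroup $\ker\lambda$.

\begin{theorem}\label{th:main}
Let $j\ge6$ and let $\Sigma$ be a homotopy sphere of dimension $2^j$ with $\lambda(\Sigma)=1$. Then
$$r(\Sigma)\le 6\qquad\text{and}\qquad N(\Sigma)\le 78.$$
In particular, the isometry group of every Riemannian metric on $\Sigma$ has dimension at most $78$.
\end{theorem}

The first half of the proof also works for highly connected manifolds, with no restriction on their Betti numbers, and gives a logarithmic bound.

\begin{theorem}\label{th:hc}
Let $j\ge 8$ and let $M$ be an $(8j+8)$-connected manifold of dimension $2^j$ with nonzero Euler characteristic. Let $\Sigma\in\Theta_{2^j}$ satisfy $\lambda(\Sigma)=1$. Then
$$r(M)\le j+1\qquad\text{or}\qquad r(M\#\Sigma)\le j+1.$$
If $M$ bounds a parallelizable manifold, then the second inequality holds.
\end{theorem}

\begin{remark}
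Let $m=2^{j-1}$ with $j\ge8$. Equivariant connected sums at fixed points give an effective action of a torus of rank $m$ on $\#_g(S^m\times S^m)$. By Theorem \ref{th:hc}, the homeomorphic manifold $\#_g(S^m\times S^m)\#\Sigma$ has $r\le\log_2m+2$ for every $g$. We do not claim that the bounds above are sharp. In particular we do not decide whether there is an exotic sphere without any circle action.
\end{remark}

In Section \ref{se:construction} we show that a torus action extends the framed bordism class of $\Sigma$ over the Thom space of the tangent representation at a fixed point. Obstructions of this type go back to Schultz \cite{S85}; for recent work see \cite{KRW26}. Their relation to the root invariant \cite{MR93} was exploited by Stolz \cite{St88}. In Section \ref{se:cohomology} we use the Steenrod algebra to restrict the tangent representation, and we prove Theorem \ref{th:hc}. In Section \ref{se:fixed} we use Lin's theorem to pass to the fixed points of an involution. This halves the dimension and replaces $h_1h_j$ by $h_1h_{j-1}$. The involution can be chosen so that no rank is lost, because the Fano plane cannot be realized over $\Z/4$. Theorem \ref{th:main} follows by induction in Section \ref{se:proof}. A computation with Adem relations is given in the Appendix.

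\section{A construction of cohomotopy classes}\label{se:construction}
From now on
$$j\ge 6,\qquad n=2^j,\qquad i=j-1,\qquad m=2^i=n/2 .$$
Cohomology has coefficients in $\F$ and is reduced for Thom spaces. We write $A$ for the Steenrod algebra, $\Sph$ for the $2$-completed sphere spectrum, and $\pi^0(X)=[X,\Sph]$. Let $\Sph=\Sph_0\leftarrow\Sph_1\leftarrow\cdots$ be a minimal Adams tower. It gives a spectral sequence whose terms contributing to $\pi^0(X)$ are
$$E_2^s(X)=\Ext_A^s(\Sigma^{-s}\F,H^*X).$$

Suppose that $X$ has cells only in positive even dimensions. We have $\Sph_0/\Sph_1=H\F$, and $\Sph_1/\Sph_2$ is the product of the spectra $\Sigma^{2^b-1}H\F$, $b\ge0$. Hence $[X,\Sph/\Sph_2]=0$, and every $\xi\in[X,\Sph/\Sph_5]$ lifts to $\Sph_2/\Sph_5$. The lift determines a class
$$\langle \xi\rangle\in E_2^2(X)\qquad\text{with}\qquad d_2\langle \xi\rangle=0 .$$
This class does not depend on the lift, since $H^{-1}X=0$. It is additive in $\xi$ and natural in $X$. In particular it is defined for $\xi\in\pi^0(X)$.

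Let $T$ be a torus and $V$ a real representation of $T$ of dimension $n$. The Thom space $BT^V$ has cells only in even dimensions, and its bottom cell is $S^n$. We call $V$
\begin{itemize}
\item \emph{admissible} if some $\xi\in\pi^0(BT^V)$ restricts on $S^n$ to an element detected by $h_1h_j$;
\item \emph{weakly admissible} if, for the $(3m-2)$-skeleton $X$ of $BT^V$, some $d_2$-cycle in $E_2^2(X)$ restricts on $S^n$ to $h_1h_j$.
\end{itemize}
An admissible representation is weakly admissible.

For the next two proofs, let $r$ be the rank of $T$, and let $P_N=(S^{2N+1})^r\to B_N=(\C P^N)^r$ be the usual approximations of the universal $T$-bundle.

\begin{proposition}\label{pr:sphere}
Suppose that $T$ acts on $\Sigma\in\Theta_n$ with a fixed point $p$, and that $\lambda(\Sigma)=1$. Then $V=T_p\Sigma$ is admissible.
\end{proposition}
\begin{proof}
We work $2$-locally and use Sullivan's splitting $G/O\simeq BSO\times\cok$. Here $\cok$ has finite homotopy groups and its inclusion into $G/O$ factors through $SG$ (\cite[Theorem 5.18]{MM79}). Let $\kappa\colon G/O\to\cok\to SG$ be the resulting map. The torsion subgroup of $\pi_n(G/O)$ is $\pi_n(\cok)$, so the composite of $\kappa$ with $SG\to G/O$ induces the identity on it.

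Collapsing the complement of an invariant disc around $p$ gives an equivariant map $f\colon\Sigma\to S^V$ which is a homotopy equivalence. Up to sign, its normal invariant $\nu\in\pi_n(G/O)$ is the image of the framed bordism class of $\Sigma$. Thus $\alpha=\kappa_*\nu\in\pi_n(SG)=\pi_n^s$ agrees with that class up to sign and the image of $J$. So $\alpha$ is detected by $h_1h_j$.

The map $f$ induces a fibre preserving homotopy equivalence of closed manifolds
$$\Sigma\times_TP_N\longrightarrow Y_N=S^V\times_TP_N .$$
Its normal invariant $Y_N\to G/O$ restricts to $\nu$ on the fibre $S^n$. Composing with $\kappa$ and with $SG\simeq Q_0S^0$, we obtain a stable cohomotopy class of $Y_N$. Subtract the pullback of its restriction to the section at infinity. The result comes from a class in $\pi^0(B_N^V)$ that restricts to $\alpha$ on $S^n$.

The groups $\pi^0(B_N^V)$ are finite. Hence the sets of extensions of $\alpha$ form an inverse system of nonempty finite sets. An element of the inverse limit is represented by a class in $\pi^0(BT^V)$.
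\end{proof}

Let $BO\langle c\rangle$ be the $(c-1)$-connected cover of $BO$ and let $MO\langle c\rangle$ be its Thom spectrum. A $(c-1)$-connected oriented $n$-manifold $M$ has a unique $O\langle c\rangle$-structure, and so has a class $[M]\in\pi_nMO\langle c\rangle$. The use of Stong's theorem to gain Adams filtration in the next proof follows Stolz \cite{St85}.

\begin{proposition}\label{pr:hc}
Let $c=8j+9$. There is a homomorphism $\bar\lambda\colon\pi_nMO\langle c\rangle\to\Z/2$ with $\bar\lambda[\Sigma]=\lambda(\Sigma)$ for $\Sigma\in\Theta_n$, which has the following property. If $T$ acts on a $(c-1)$-connected $n$-manifold $M$ with a fixed point $p$, and $\bar\lambda[M]=1$, then $V=T_pM$ is weakly admissible.
\end{proposition}
\begin{proof}
Let $k\ge8j$ and $k\equiv0,1,2,4\pmod 8$. By Stong's computation \cite{Sto63}, in degrees at most $4n$ the algebra $H^*BO\langle k\rangle$ is generated by Steenrod operations on the fundamental class. Therefore each of the five maps
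$$BO\langle 8j+9\rangle\to BO\langle 8j+8\rangle\to BO\langle 8j+4\rangle\to BO\langle 8j+2\rangle\to BO\langle 8j+1\rangle\to BO\langle 8j\rangle$$
is zero on reduced cohomology in this range. By the Thom isomorphism the same holds for the induced maps between the spectra $MO\langle k\rangle/S^0$. The attaching map $\Sigma^{-1}(MO\langle c\rangle/S^0)\to S^0$ factors through all five of them, so it has Adams filtration at least $5$ on the $2n$-skeleton. Hence the unit $S^0\to\Sph/\Sph_5$ extends to a map
$$\varphi\colon MO\langle c\rangle^{(2n)}\longrightarrow\Sph/\Sph_5 .$$
Fix $\varphi$, and define $\bar\lambda(a)$ by $\langle\varphi_*a\rangle=\bar\lambda(a)\,h_1h_j$. Then $\bar\lambda[\Sigma]=\lambda(\Sigma)$, because $\varphi$ extends the unit.

Now let $Y=M\times_TP_N$ with $N$ large, and let $\tau$ be its vertical tangent bundle. The virtual bundle $V-\tau$ is trivialized on the section $B_N\subset Y$ given by $p$. The pair $(Y,B_N)$ is $(c-1)$-connected, so $V-\tau$ lifts to $BO\langle c\rangle$. The fibrewise Pontrjagin--Thom construction gives a stable map
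$$B_N^V\longrightarrow Y^{V-\tau}\longrightarrow MO\langle c\rangle$$
whose restriction to $S^n$ is $\pm[M]$. On the $(3m-2)$-skeleton it compresses into $MO\langle c\rangle^{(2n)}$. Let $\xi$ be its composite with $\varphi$. Then $\langle\xi\rangle$ is the required class.
\end{proof}

\section{Cohomology of the Thom space}\label{se:cohomology}
For an $A$-module $N$ we put $H^s_d(N)=\Ext^s_A(\Sigma^d\F,N)$, and we write $N_{<e}$ for the quotient of $N$ by the elements of degree at least $e$. We abbreviate $\Ext_A^{s,t}(\F,\F)$ to $\Ext^{s,t}$, so that $H^s_d(\Sigma^e\F)=\Ext^{s,e-d}$.

The \emph{double} $DN$ has $(DN)^{2e}=N^e$, with $\Sq^{2a}$ acting as $\Sq^a$ and the odd squares acting as zero. There is a natural map $\delta\colon H^s_d(N)\to H^s_{2d}(DN)$. We use the following facts from \cite{A60,W67,L08}.
\begin{enumerate}
\item[(E1)] The classes $h_b\in\Ext^{1,2^b}$ form a basis of $\Ext^{1,*}$. The products $h_bh_c$ with $b\le c$ and $c\ne b+1$ form a basis of $\Ext^{2,*}$. In particular $\dim\Ext^{2,t}\le1$.
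\item[(E2)] If $b\le c\le i-2$ and $c\ne b+1$, then $h_bh_ch_i\ne0$.
\item[(E3)] The map $\delta\colon\Ext^{s,t}\to\Ext^{s,2t}$ is multiplicative, sends $h_b$ to $h_{b+1}$, and is injective for $s\le3$.
\item[(E4)] For $j\ge6$ we have $d_2(h_2h_j)=h_0h_2h_{j-1}^2\neq0$.
\end{enumerate}

\begin{lemma}\label{lm:onto}
Let $N$ be an $A$-module of finite type concentrated in degrees at least $m$. Then the following maps are surjective:
\begin{enumerate}
\item[(1)] $\delta\colon H^2_{-1}(N)\to H^2_{-2}(DN)$;
\item[(2)] multiplication by $h_i$, from $H^1_{m-1}(N_{<3m/2})$ to $H^2_{-1}(N_{<3m/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For finite $N$ we use induction on the dimension, applying the four lemma to a one dimensional submodule $\Sigma^e\F$ of top degree.

For (1) we need that $\delta\colon\Ext^{s,e+1}\to\Ext^{s,2e+2}$ is onto for $s=2$ and injective for $s=3$. This follows from (E1) and (E3). For infinite $N$ we pass to the inverse limit over the modules $N_{<e}$, whose groups $H^s_d$ are finite.

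For (2) put $t=e-m+1$, so that $1\le t\le m/2$. We need that $h_i\colon\Ext^{s,t}\to\Ext^{s+1,t+m}$ is onto for $s=1$ and injective for $s=2$. This follows from (E1) and (E2).
\end{proof}

Let $I$ be the augmentation ideal of $A$. In the bar complex, a class in $H^1_d(N)$ is represented by an $A$-linear map $c\colon I\to N$ that raises degree by $d$. We call such a map a \emph{cocycle of degree $d$}. Put
$$R=\F[x,x^{-1}],\qquad R_k=x^k\F[x],\qquad \Sq^ax^d=\binom dax^{d+a}.$$
The formula $e_d(\theta)=\theta x^d$ defines a cocycle $e_d$ of degree $d$ with values in $R_{d+1}$. It is a coboundary in $R$.

For a power $q\ge8$ of $2$, the Adem relations give
\begin{equation}\label{eq:rho}
\Sq^q\Sq^2+\Sq^4\Sq^{q-2}+\Sq^2\Sq^q+\Sq^{q+1}\Sq^1=0 .
\end{equation}
Let $c\colon I\to R/R_{d+L+1}$ be a cocycle of degree $d$, and write $c(\Sq^a)=c_ax^{d+a}$ for $1\le a\le L$. For $q<L$ we define an element of $R$ by
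$$\rho_q(c)=\Sq^q(c_2x^{d+2})+\Sq^4(c_{q-2}x^{d+q-2})+\Sq^2(c_qx^{d+q})+\Sq^{q+1}(c_1x^{d+1}).$$
The following lemma is proved in the Appendix.

\begin{lemma}\label{lm:adem}
Let $c$ be as above, with $d\equiv3\pmod4$, $L\ge8$ and $c_1=0$.
\begin{enumerate}
\item[(1)] If $d\equiv7\pmod 8$ and $q$ is a power of $2$ with $8\le q<L$, then $\rho_q(c)=c_2\binom{d+2}{q}x^{d+q+2}$.
\item[(2)] If $d\neq-1$ and the largest power $q$ of $2$ dividing $d+1$ satisfies $q+2\le L$, then $c_2=0$.
\end{enumerate}
\end{lemma}

We write $T$ additively. Let $E\cong\F^r$ be its $2$-torsion subgroup. Since $n$ is even, $V$ is a sum of $m$ complex lines. We call their characters, trivial ones included, the \emph{weights} of $V$. A weight $w$ restricts to an element $\bar w\in E^*=H^1(BE)$. For $s\in E$ let $k(s)$ be the number of weights with $w(s)\ne0$. Thus the fixed subspace $V^s$ has real dimension $n-2k(s)$.

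We have $H^*(BT^V)=D\mathcal M$, where
$$\mathcal M=H^*(BE)\cdot u,\qquad |u|=m,\qquad \Sq\,u=\prod_w(1+\bar w)\,u=(1+\omega_1+\omega_2+\cdots)\,u .$$
For $s\ne0$ and $k=k(s)$, restriction to $\langle s\rangle$ is an $A$-linear map $\mathcal M\to\Sigma^{m-k}R_k$ that sends $u$ to $x^k$. If $k$ is even, then $R_k/R_{k+2}=\Sigma^k\F\oplus\Sigma^{k+1}\F$.

\begin{proposition}\label{pr:weights}
Suppose that $E$ acts faithfully on $V$. Let $y\in H^2_{-1}(\mathcal M_{<3m/2})$ be a class such that $\delta y$ is a $d_2$-cycle which restricts to $h_1h_j$ on $S^n$. Then there is a subgroup $U\subset E$ of index at most $2$ such that for every nonzero $s\in U$:
\begin{enumerate}
\item[(1)] $k=k(s)$ equals $m/2$ or $m$;
\item[(2)] the image of $y$ in $H^2_{k-1-m}(R_k/R_{k+2})=\Ext^{2,m+1}\oplus\Ext^{2,m+2}$ is $(h_0h_i,0)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lm:onto}(2), $y=h_i\cdot[c]$ for a cocycle $c\colon I\to\mathcal M_{<3m/2}$ of degree $m-1$. On the bottom class $y$ restricts to $h_0h_i$, so $c(\Sq^1)=u$. Write $c(\Sq^2)=gu$ with $g\in E^*$.

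The relation $\Sq^1\Sq^1=0$ gives $\omega_1=0$. Hence the $(n+2)$-skeleton of $BT^V$ is a wedge of $S^n$ and $r$ copies of $S^{n+2}$. The components of $\delta y$ on these copies are $h_2h_j$ multiplied by the coordinates of $g$. They are $d_2$-cycles, so $g=0$ by (E4).

The relation $\Sq^2\Sq^2=\Sq^3\Sq^1$ now gives $\omega_3=0$. By the Wu formula, $\Sq^1\omega_2=\omega_1\omega_2+\omega_3=0$. Therefore $\omega_2=\ell^2$ for some $\ell\in E^*$. Put $U=\ker\ell$.

Let $s\in U$ be nonzero and let $k=k(s)$, so that $0<k\le m$. The restrictions of $\omega_1$ and $\omega_2$ to $\langle s\rangle$ vanish, so $k$ and $\binom k2$ are even. That is, $4$ divides $k$. The cocycle $c$ restricts to a cocycle $I\to R/R_{k+m/2}$ of degree $k-1$ whose first two coefficients are $1$ and $0$. This proves (2).

The first two coefficients of $e_{k-1}$ are $1$ and $1$. The sum of the two cocycles therefore has first two coefficients $0$ and $1$. Apply Lemma \ref{lm:adem}(2) to this sum, with $d=k-1$ and $L=m/2\ge16$. It shows that the largest power $q$ of $2$ dividing $k$ satisfies $q+2>m/2$. Hence $m/2$ divides $k$, which proves (1).
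\end{proof}

We record one consequence. Suppose that $k(s)=m/2$ for all nonzero $s$ in a subgroup $U'\subset E$. Then the character of $V$ vanishes on $U'\setminus\{0\}$, so
\begin{equation}\label{eq:regular}
\text{every element of $(U')^*$ is the restriction of exactly $m/|U'|$ weights.}
\end{equation}
In particular $\dim U'\le j-1$.

\begin{proof}[Proof of Theorem \ref{th:hc}]
We have $\bar\lambda[M\#\Sigma]=\bar\lambda[M]+1$. So one of $M$ and $M\#\Sigma$, call it $M'$, has $\bar\lambda[M']=1$. If $M$ bounds a parallelizable manifold, then $[M]=0$ and $M'=M\#\Sigma$.

Let a torus $T$ of rank $r$ act effectively on $M'$. Since $\chi(M')\ne0$, there is a fixed point. The tangent representation $V$ at this point is faithful, and it is weakly admissible by Proposition \ref{pr:hc}. By Lemma \ref{lm:onto}(1), Proposition \ref{pr:weights} applies and gives a subgroup $U$.

An element $s$ with $k(s)=m$ acts on $V$ as $-1$, so there is at most one such element. Choose a subgroup $U'\subset U$ of index at most $2$ that does not contain it. By \eqref{eq:regular}, $r-2\le\dim U'\le j-1$.
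\end{proof}

\section{Fixed points of involutions}\label{se:fixed}
We use two forms of Lin's theorem.
\begin{enumerate}
\item[(L1)] The inclusion of the constants $\F\to R$ induces isomorphisms $\Ext^{s,-d}\cong H^s_d(R)$.
\item[(L2)] For the trivial action of a group $C$ of order $2$, the unit $\Sph\to\Sph^{tC}$ of the Tate construction is an equivalence.
\end{enumerate}
Statement (L1) is the theorem of \cite{LDMA80}, dualized by means of the residue pairing $R\otimes R\to\Sigma^{-1}\F$. Statement (L2) is the theorem of \cite{L80}. Recall that $\Sph^{tC}$ is the colimit over $K$ of the function spectra $F(\mathbb RP_{-K}^\infty,\Sph)$, and that $H^*(\mathbb RP^\infty_{-K})=R_{-K}$.

\begin{lemma}\label{lm:tate}
Let $k\in\{m/2,m\}$ and $d=k-1-m$. Suppose that $y\in H^2_d(R_k)$ has image $(h_0h_i,0)$ in $H^2_d(R_k/R_{k+2})$. Then $k=m/2$, and the image of $y$ in $H^2_d(R)$ is $h_0h_{i-1}$.
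\end{lemma}
\begin{proof}
By (L1) and (E1), the group $H^2_d(R)=\Ext^{2,m+1-k}$ is zero if $k=m$, and is spanned by $h_0h_{i-1}$ if $k=m/2$. So it suffices to show that the image of $y$ is not zero. Suppose that it is zero.

The class $h_i\cdot[e_{k-1}]\in H^2_d(R_k)$ maps to zero in $H^2_d(R)$, and maps to $(h_0h_i,h_1h_i)$ in $H^2_d(R_k/R_{k+2})$. Hence $y+h_i\cdot[e_{k-1}]$ comes from a class $y'\in H^2_d(R_{k+1})$ with the following two properties. It maps to zero in $H^2_d(R)$, and it maps to $h_1h_i$ in $H^2_d(R_{k+1}/R_{k+2})=\Ext^{2,m+2}$.

By the first property, $y'=\partial[c]$ for a cocycle $c\colon I\to R/R_{k+1}$ of degree $d$, where $\partial$ is the connecting homomorphism. In the notation of Section \ref{se:cohomology}, $L=m+1$. Since $d$ is odd, we may add $e_d$ to $c$ if necessary and assume that $c_1=0$.

By \eqref{eq:rho}, the chain
$$[\Sq^m|\Sq^2]+[\Sq^4|\Sq^{m-2}]+[\Sq^2|\Sq^m]+[\Sq^{m+1}|\Sq^1]$$
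is a cycle in the bar complex of $A$. The class $h_ih_1$ takes the value $1$ on it. The image of $\partial[c]$ in $\Ext^{2,m+2}$ takes on it the value given by the coefficient of $x^{k+1}$ in $\rho_m(c)$. By the second property of $y'$ and Lemma \ref{lm:adem}(1), we get
$$c_2\binom{d+2}{m}=1 .$$
If $k=m$, then $d+2=1$ and the binomial coefficient vanishes. If $k=m/2$, then $d+1=-m/2$, and $c_2=0$ by Lemma \ref{lm:adem}(2). In both cases we have a contradiction.
\end{proof}

\begin{proposition}\label{pr:descent}
Suppose that $V$ is admissible and that $E$ acts faithfully on $V$. Then there is a subgroup $U\subset E$ of index at most $2$ such that $k(s)=m/2$ for every nonzero $s\in U$. If $j\ge7$, then for each such $s$ the representation $V^s$ of the torus $T/\langle s\rangle$, which has dimension $2^{j-1}$, is admissible.
\end{proposition}
\begin{proof}
Let $\xi\in\pi^0(BT^V)$ restrict to an element detected by $h_1h_j$. By Lemma \ref{lm:onto}(1) there is $y\in H^2_{-1}(\mathcal M)$ with $\delta y=\langle\xi\rangle$. Let $U$ be the subgroup that Proposition \ref{pr:weights} gives for the truncation of $y$. Let $s\in U$ be nonzero, and put $C=\langle s\rangle$. Lemma \ref{lm:tate} applies to the restriction of $y$ to $C$. It shows that $k(s)=m/2$ and that this restriction maps to $h_0h_{i-1}$ in $H^2_*(R)$. In particular $V^s$ has real dimension $m$.

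Give $\Sph$ the trivial $T$-action, so that $\pi^0(BT^V)=\pi_0F(S^V,\Sph)^{hT}$. There are maps of spectra with $T/C$-action
$$F(S^V,\Sph)^{hC}\longrightarrow F(S^{V^s},\Sph^{hC})\longrightarrow F(S^{V^s},\Sph^{tC})\longleftarrow F(S^{V^s},\Sph);$$
see \cite[Chapter I]{NS18} for the residual action on the Tate construction. The last map is an equivalence by (L2). Taking homotopy fixed points for $T/C$, we obtain from $\xi$ a class in $\pi^0(B(T/C)^{V^s})$. Let $\alpha'\in\pi_m\Sph$ be its restriction to the bottom cell. It remains to show that $\alpha'$ is detected by $h_1h_{j-1}$.

For $K$ large put $Z=\Sigma^m\mathbb RP^\infty_{-K}$, and consider the maps
$$S^m\longleftarrow Z\longrightarrow \Sigma^m\mathbb RP^\infty_{m}=BC^V\longrightarrow BT^V .$$
By the construction of $\alpha'$, the pullbacks of $\alpha'$ and $\xi$ to $Z$ agree. Both $\alpha'$ and $\xi$ lift to $\Sph_2$. Two lifts to $\Sph_2$ of one element of $\pi^0(Z)$ have the same class in $E_2^2(Z)$, because $H^{-1}(Z)$ is spanned by $x^{-m-1}$, which is not annihilated by $I$. Hence $\langle\alpha'\rangle$ and $\langle\xi\rangle$ have the same image in $E_2^2(Z)$. As $K$ is large, this group is $H^2_{-m-2}(R)$.

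By (L1), the image of $\langle\alpha'\rangle$ is $\langle\alpha'\rangle$ itself. The map $H^*(BT^V)\to H^*(Z)$ is the double of the restriction $\mathcal M\to\Sigma^{m/2}R_{m/2}$, followed by the squaring map $DR\to R$. Squaring preserves the constants. So the image of $\langle\xi\rangle=\delta y$ is $\delta(h_0h_{i-1})=h_1h_{j-1}$. Therefore $\langle\alpha'\rangle=h_1h_{j-1}$.
\end{proof}

To repeat this step we need an involution for which the new representation is again faithful on the $2$-torsion.

\begin{lemma}\label{lm:fano}
Suppose that $E$ acts faithfully on $V$. Let $U\subset E$ be a subgroup of index at most $2$ with $\dim U\ge5$, such that $k(s)=m/2$ for all nonzero $s\in U$. Then there is a nonzero $s\in U$ such that the $2$-torsion subgroup of $T/\langle s\rangle$ acts faithfully on $V^s$.
\end{lemma}
\begin{proof}
Let $W\subset E^*$ be the set of restrictions of the weights. It spans $E^*$, and by \eqref{eq:regular} it maps onto $U^*$.

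We first find a subspace $U_3\subset U$ of dimension $3$ whose annihilator $U_3^\perp\subset E^*$ is spanned by elements of $W$. If $U=E$, then $W=E^*$ and any subspace of dimension $3$ will do. Otherwise $U=\ker\ell$ with $\ell\neq0$, and we claim that $\ell=a+a'+a''$ for some $a,a',a''\in W$.

For all $a,a'\in W$, one of $a+a'$ and $a+a'+\ell$ lies in $W$. If the second ever does, the claim holds. If not, $W$ is closed under addition. Then $W=E^*$ and we take $a=a'=a''=\ell$. This proves the claim.

Since $\dim U\ge5$, we may choose $U_3\subset U\cap\ker a\cap\ker a'$. Then $a,a',a''\in U_3^\perp$, so the span of $W\cap U_3^\perp$ contains $\ell$. This span also maps onto the annihilator of $U_3$ in $U^*$. Hence it is all of $U_3^\perp$.

Choose $r-3$ weights whose restrictions form a basis of $U_3^\perp$. Let $Q$ be their common kernel in the $4$-torsion subgroup of $T$. Then $Q$ is a free $\Z/4$-module of rank $3$, and its $2$-torsion subgroup is $U_3$. We regard weights as homomorphisms $Q\to\Z/4$.

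Suppose that the conclusion fails for all seven nonzero elements $s\in U_3$. Then for each of them there is $t_s\in T\setminus\langle s\rangle$ with $2t_s\in\langle s\rangle$, such that
\begin{equation}\label{eq:incidence}
w(s)=0\ \Longrightarrow\ w(t_s)=0\qquad\text{for every weight }w .
\end{equation}
In particular $t_s\in Q$. If $2t_s=0$, then $t_s\in U_3\setminus\langle s\rangle$. In that case \eqref{eq:regular} gives a weight that vanishes on $s$ but not on $t_s$, contrary to \eqref{eq:incidence}. So $2t_s=s$. It follows that $w(t_s)$ is a unit of $\Z/4$ whenever $w(s)\ne0$.

Let $s_1,s_2,s_3$ be a basis of $U_3$. Write $t_1,t_{12},t_{123},\dots$ for the elements attached to $s_1$, $s_1+s_2$, $s_1+s_2+s_3,\dots$. Then $t_1,t_2,t_3$ is a basis of $Q$. After changing their signs we may assume that $t_{123}=t_1+t_2+t_3$. By \eqref{eq:regular}, every linear form on $U_3$ is the restriction of a weight.

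A weight restricting to $s_3^*$ vanishes on $t_1,t_2,t_{12}$ and is a unit on $t_3$. Hence $t_{12}=bt_1+b't_2$, where $b,b'$ are units because $2t_{12}=s_1+s_2$. A weight $w$ restricting to $s_1^*+s_2^*$ vanishes on $t_3$, $t_{123}$ and $t_{12}$. Hence $w(t_2)=-w(t_1)$, and since this is a unit, $b=b'$. Thus $t_{12}=\pm(t_1+t_2)$. In the same way $t_{13}=\pm(t_1+t_3)$ and $t_{23}=\pm(t_2+t_3)$.

Finally, a weight $w$ restricting to $s_1^*+s_2^*+s_3^*$ vanishes on $t_{12}$, $t_{13}$ and $t_{23}$. Therefore
$$2w(t_1)=w(t_1+t_2)+w(t_1+t_3)-w(t_2+t_3)=0 .$$
This is impossible, since $w(t_1)$ is a unit of $\Z/4$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{se:proof}
\begin{proof}[Proof of Theorem \ref{th:main}]
We first prove the following statement for all $j\ge6$:
\begin{quote}
If a torus $T$ has an admissible representation of dimension $2^j$ on which its $2$-torsion subgroup acts faithfully, then $T$ has rank at most $6$.
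\end{quote}
Suppose not, and take a counterexample $(T,V)$ with $j\ge 6$ minimal. The subgroup $U$ of Proposition \ref{pr:descent} has dimension at least $6$. By \eqref{eq:regular} we have $\dim U\le j-1$, so $j\ge7$. Choose $s\in U$ as in Lemma \ref{lm:fano}. The torus $T/\langle s\rangle$ has the same rank as $T$, and its $2$-torsion subgroup acts faithfully on $V^s$. By Proposition \ref{pr:descent}, $V^s$ is an admissible representation of dimension $2^{j-1}$. This contradicts the minimality of $j$.

Now let a torus $T$ act effectively on $\Sigma$. Since $\chi(\Sigma)=2$, there is a fixed point. The tangent representation at this point is faithful, and it is admissible by Proposition \ref{pr:sphere}. Hence $r(\Sigma)\le6$.

A compact Lie group acting effectively on $\Sigma$ therefore has rank at most $6$. By the classification, a simple compact Lie group of rank $\rho\le6$ has dimension at most $13\rho$. So a compact Lie group of rank at most $6$ has dimension at most $78$, and $N(\Sigma)\le78$. The statement about metrics follows because the isometry group of a closed Riemannian manifold is a compact Lie group acting smoothly and effectively.
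\end{proof}

\section{Appendix}
Here we verify \eqref{eq:rho} and prove Lemma \ref{lm:adem}. For a positive multiple $b$ of $4$, the Adem relations give
\begin{align*}
\Sq^1\Sq^{b-2}&=\Sq^{b-1},& \Sq^2\Sq^{b-1}&=\Sq^{b+1}+\Sq^b\Sq^1,\\
\Sq^1\Sq^{b}&=\Sq^{b+1},& \Sq^2\Sq^{b}&=\Sq^{b+2}+\Sq^{b+1}\Sq^1 .
\end{align*}
They also give
$$\Sq^4\Sq^4=\Sq^7\Sq^1+\Sq^6\Sq^2,\qquad \Sq^4\Sq^{q-2}=\Sq^{q+2}+\Sq^q\Sq^2,$$
where $q\ge8$ is a power of $2$. Adding the last relation to the one for $\Sq^2\Sq^q$ yields \eqref{eq:rho}.

Let $c$ be as in Lemma \ref{lm:adem}. Apply $c$ to the first four relations. The terms ending in $\Sq^1$ contribute nothing, since $c_1=0$. Since $d\equiv3\pmod4$, the four numbers
$$\binom{d+b-2}{1},\qquad\binom{d+b-1}{2},\qquad\binom{d+b}{1},\qquad\binom{d+b}{2}$$
are odd. We obtain $c_{b-2}=c_{b-1}=c_{b+1}=c_b$ if $b+1\le L$, and $c_{b+2}=c_b$ if $b+2\le L$. By induction on $b$,
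\begin{equation}\label{eq:constant}
c_2=c_3=\dots=c_{b+1}\qquad\text{for every multiple $b$ of $4$ with $4\le b<L$.}
\end{equation}

Suppose that $d\equiv7\pmod8$ and $8\le q<L$. By \eqref{eq:constant},
$$\rho_q(c)=c_2\left(\binom{d+2}{q}+\binom{d+q-2}{4}+\binom{d+q}{2}\right)x^{d+q+2}.$$
Here $d+q-2\equiv5$ and $d+q\equiv7\pmod8$, so the last two binomial coefficients are odd. This proves (1).

Now let $q$ be the largest power of $2$ dividing $d+1$, and assume that $q+2\le L$. If $q\ge8$, then $\rho_q(c)=0$, because $c$ is $A$-linear and the relation \eqref{eq:rho} has degree at most $L$. The number $d+2$ is one more than an odd multiple of $q$, so $\binom{d+2}{q}$ is odd. Hence $c_2=0$ by (1).

If $q=4$, then $d\equiv3\pmod 8$. Since $L\ge8$, we may apply $c$ to the relation for $\Sq^4\Sq^4$. This gives
$$c_4\binom{d+4}{4}=c_2\binom{d+2}{6}.$$
The binomial coefficient on the left is odd and the one on the right is even. So $c_4=0$, and $c_2=0$ by \eqref{eq:constant}. This proves (2).

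\end{document}
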